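# Finite-time blow-up for the Chern–Simons–Dirac system from smooth compactly supported data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that large-data global regularity fails for the Chern–Simons–Dirac system on $\mathbb R^{1+2}$. For every mass and every coupling constant we construct smooth data, with compactly supported spinor, whose solution collapses in finite time by concentrating a vortex. The same holds for every compact gauge group that acts nontrivially at the Lie algebra level. The proof rests on a pointwise cancellation that resembles the null structure found by Huh and Oh.

## 1. Introduction

Let $\psi:\mathbb R^{1+2}\to\mathbb C^2$, let $A$ be a real 1-form, and put $F=dA$ and $\mathbf D_\mu=\partial_\mu-iA_\mu$. In the conventions of [HO], the Chern–Simons–Dirac system is
$$
(\mathbf D_0+\sigma^1\mathbf D_1+\sigma^2\mathbf D_2+im\sigma^3)\psi=0,\qquad F_{\mu\nu}=-\frac2\kappa\,\epsilon_{\mu\nu\lambda}J^\lambda. \tag{CSD}
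$$
Here $\sigma^j$ are the Pauli matrices, $\epsilon_{012}=1$, $J^0=|\psi|^2$ and $J^j=\psi^\dagger\sigma^j\psi$. The charge $\|\psi\|_{L^2}^2$ is conserved and scale-critical. The conserved energy has no sign.

By *smooth data* we mean a spinor $\mathring\psi\in C_c^\infty(\mathbb R^2)$ and a 1-form $\mathring A$, bounded with all its derivatives, such that $\partial_1\mathring A_2-\partial_2\mathring A_1=-\frac2\kappa|\mathring\psi|^2$. Smooth data have a local smooth solution, unique up to gauge. The global regularity problem asks whether this solution always exists for all time.

### Previous results

After the first local theory of Huh [H], Huh and Oh [HO] uncovered a null structure and proved local well-posedness in $H^s$ for $s>1/4$. See also [O, BCM2, P]. The preprint [A] announces the range $s>0$ in the Coulomb gauge.

Chae and Oh [CO] proved global existence and decay for $m\ne0$ and small, smooth, compactly supported spinors, for general gauge groups. They note that no large-data result is available, even in the abelian case. Lee and Yang [LY] still list global existence as unknown in 2026.

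The closest relativistic systems are globally well-posed for large data. These include Chern–Simons–Higgs [CC, ST], one-dimensional Chern–Simons–Dirac [BCM1], and two-dimensional Maxwell–Dirac [DS] and Dirac–Klein–Gordon [GP]. Blow-up is known for the nonrelativistic Chern–Simons–Schrödinger equation [BBS, KKO]. To my knowledge, no blow-up solution of (CSD) was known.

### New results

For an integer $k\geq1$ put
$$
\Psi_k(x)=\sqrt{2|\kappa|}\,\frac{k|x|^{k-1}}{1+|x|^{2k}},\qquad \|\Psi_k\|_{L^2}^2=2\pi|\kappa|k .
$$
This is the modulus of the static Liouville vortex [JP, LB, CKP].

**Theorem 1.** *Let $\kappa\neq0$, $m\in\mathbb R$ and $\delta>0$, and let $k\ge2$ be an integer. For every sufficiently small $\tau>0$ there are smooth data with*
$$
\operatorname{supp}\mathring\psi\subset\{|x|\le 3\tau/2\},\qquad \big|\,\|\mathring\psi\|_{L^2}^2-2\pi|\kappa|k\,\big|<\delta,
$$
*whose solution is smooth on $[0,\tau)\times\mathbb R^2$ and blows up at time $\tau$. More precisely, write $t=\tau-x^0$. For every $\varepsilon>0$,*
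$$
\Big|\,|\psi(x^0,x)|-t^{-2}\Psi_k(x/t^2)\Big|\le C_\varepsilon\, t^{-1-\varepsilon}\langle x/t^2\rangle^{-k}\qquad\text{for } |x|\le t. \tag{1.1}
$$

Estimate (1.1) is gauge invariant. It shows that $\|\psi\|_{L^\infty}\gtrsim t^{-2}$ and that the charge $2\pi|\kappa|k$ concentrates at a point. By Sobolev embedding and interpolation, $\|\psi\|_{H^s}\gtrsim t^{-2s}$ for every $s>0$, in every gauge.

**Corollary 2.**

(a) *For any finite set of points in $\mathbb R^2$, there are smooth data whose solution blows up simultaneously at all of them.*

(b) *Let a compact Lie group act unitarily on a finite-dimensional space, with nonzero Lie algebra action. Then the associated Chern–Simons–Dirac system of [CO, §1.2] has smooth solutions, with compactly supported spinor, that blow up in finite time.*

We make no claim about stability, about smooth blow-up with $k=1$, or about general data of small charge.

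### Method

The key observation of [HO] is that, once (CSD) is differentiated into wave equations, the tensor $\epsilon_{\mu\nu\lambda}$ and the spinor algebra cancel the strongest self-interaction. Huh and Oh use this in Fourier space to prove estimates. A similar cancellation appears pointwise in our construction of a singularity.

With $\gamma^0=\sigma^3$, $\gamma^1=i\sigma^2$ and $\gamma^2=-i\sigma^1$, the curvature term in the squared Dirac equation is
$$
\tfrac12F_{\mu\nu}\gamma^\mu\gamma^\nu\psi=\tfrac{2i}\kappa\,(\psi^\dagger\sigma^3\psi)\,\psi ,
$$
so only the Dirac null form survives. Near a vortex, one component of $\psi$ is large and the other is small. When the wave equation for the small component is written in factored form, the large component drops out (Lemma 3). This turns the collapse into a regular perturbation problem.

We solve that problem to all orders by alternating corrections near the vortex and near the light cone, an idea of Krieger, Schlag and Tataru [KST]. Every correction is kept smooth across the cone; compare Kadar [K] for the critical wave equation. We then remove the remaining error by evolving outward from the axis $r=0$, so no spectral analysis is needed. The solutions are relativistic analogues of those of Bourgain and Wang [BW].

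The reflection $x^2\mapsto-x^2$, $\psi\mapsto\sigma^1\psi$ changes $(\kappa,m)$ into $(-\kappa,-m)$. Multiplying $\psi$ by a constant rescales $\kappa$. **We therefore take $\kappa=2$** and allow any real $m$.

## 2. Equivariant reduction and the null identity

Let $(r,\theta)$ be polar coordinates and $t=\tau-x^0$. Consider
$$
\psi=\begin{pmatrix}-v\,e^{-ik\theta}\\ u\,e^{-i(k-1)\theta}\end{pmatrix},\qquad A=(m+\phi)\,dt+(w-k)\,d\theta, \tag{2.1}
$$
where $u,v$ are complex and $\phi,w$ are real functions of $(t,r)$. We have $\mathbf D_1\pm i\mathbf D_2=e^{\pm i\theta}(\partial_r\pm\frac ir\mathbf D_\theta)$ and $J^1+iJ^2=-2\bar vue^{i\theta}$. Hence (CSD) becomes
$$
\begin{gathered}
(\partial_t-i\phi-2im)v+\Big(\partial_r+\frac{1-w}r\Big)u=0,\qquad (\partial_t-i\phi)u+\Big(\partial_r+\frac wr\Big)v=0,\\
w_r=-r(|u|^2+|v|^2),\qquad \phi_r=-2\operatorname{Im}(\bar uv),\qquad w_t=2r\operatorname{Re}(\bar uv).
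\end{gathered}\tag{2.2}
$$
Set $U=ru$, $V=tv$, $\Phi=t\phi$ and
$$
\rho=r/t,\quad D=r\partial_r,\quad T=t\partial_t,\quad \nabla=T-i\Phi,\quad P=\nabla-1-2imt .
$$
Then (2.2) says that the following five quantities vanish:
$$
\begin{aligned}
e_1&=(D-w)U+\rho^2PV, &\qquad \mathcal C&=(D+w)V+\nabla U,\\
e_2&=Dw+|U|^2+\rho^2|V|^2, & \mathcal K&=Tw-2\operatorname{Re}(\bar UV),\\
e_3&=D\Phi+2\operatorname{Im}(\bar UV).
\end{aligned}
$$
We will replace $\mathcal C=\mathcal K=0$ by the wave equation for $V$. With an auxiliary unknown $G$, this equation reads $e_4=e_5=0$, where
$$
e_4=(D-w)V-\rho^2G,\qquad e_5=(D+2+w)G-(\nabla-2)PV-2|V|^2V .
$$
Neither expression contains $U$.

**Lemma 3 (null identity).** *For arbitrary smooth $U,V,G$ and real $w,\Phi$,*
$$
(D-w)\mathcal C-U\mathcal K=\nabla e_1+2Ve_2-iUe_3+(D+w)e_4+\rho^2e_5, \tag{2.3}
$$
$$
D\mathcal K+2\operatorname{Re}(\bar U\mathcal C)=Te_2-2\operatorname{Re}(\bar Ve_1). \tag{2.4}
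$$

*Proof.* We have $[D-w,\nabla]=Tw-iD\Phi=2\bar UV+\mathcal K-ie_3$. Therefore
$$
(D-w)\nabla U=\nabla e_1-\rho^2(\nabla-2)PV+2|U|^2V+(\mathcal K-ie_3)U .
$$
Since $(D-w)(D+w)=(D+w)(D-w)+2(Dw)$, we also have
$$
(D-w)(D+w)V=(D+w)e_4+\rho^2(D+2+w)G+2(e_2-|U|^2-\rho^2|V|^2)V .
$$
In the sum the terms $\pm2|U|^2V$ cancel, which gives (2.3).

For (2.4), combine
$$
TDw=Te_2-2\operatorname{Re}(\bar U\nabla U)-2\rho^2\operatorname{Re}(\bar VPV)
$$
with $D(\bar UV)=\overline{(D-w)U}\,V+\bar U(D+w)V$. ∎

The vortex is described by
$$
Q(y)=\frac{2ky^k}{1+y^{2k}},\qquad W(y)=k\,\frac{1-y^{2k}}{1+y^{2k}} .
$$
With $D=y\partial_y$, these satisfy
$$
DQ=WQ,\qquad DW=-Q^2,\qquad Q^2+W^2=k^2. \tag{2.5}
$$

*Remark.* For $m=0$, conformal inversion of the vortex gives an explicit solution in $r<t$:
$$
U=V=(1-\rho^2)^{-1/2}\,Q\Big(\frac r{t^2-r^2}\Big),\qquad w=W\Big(\frac r{t^2-r^2}\Big),\qquad \Phi=0 .
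$$
It suggests the scale $r\sim t^2$. It behaves like $(t-r)^{k-1/2}$ at the light cone, so it does not arise from smooth data. We do not use it below.

## 3. Solving outward from the axis

Call a smooth function of $(t,r)$, defined for $r>0$, *negligible* if it and all its derivatives are $O(r^N)$ for every $N$, uniformly on its domain.

**Lemma 4.** *Let $\Lambda$ be a real diagonal matrix and $q:\mathbb R^n\to\mathbb R^n$ a homogeneous quadratic map. On $\mathbb R\times(0,r_1]$, let $H$ be negligible and let $B$ be a smooth matrix with $|\partial_t^i\partial_r^jB|\le C_{ij}r^{-i-j}$. Then for some $r_0>0$ the equation*
$$
r(\partial_r+\Lambda\partial_t)Y=BY+q(Y)+H
$$
*has a negligible solution on $\mathbb R\times(0,r_0]$. If $B$ and $H$ are independent of $t$, so is $Y$.*

*Proof.* Use the maximum norm on $\mathbb R^n$ and put $\|Y\|_N=\sup r^{-N}|Y|$. The operator
$$
(IY)_j(t,r)=\int_0^rY_j\big(t-\Lambda_j(r-r'),r'\big)\frac{dr'}{r'}
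$$
is a right inverse of $r(\partial_r+\Lambda\partial_t)$, and $\|IY\|_N\le N^{-1}\|Y\|_N$.

Let $M$ bound the operator norm of $B+q'(Y)$ for $|Y|\le1$, and put $L=2M+2$. Choose $r_0\le\min(1,r_1)$ so that $\|H\|_L\le1$. Then $Y\mapsto I(BY+q(Y)+H)$ is a contraction on the continuous functions with $\|Y\|_L\le1$.

Let $Y_l$ be its iterates starting from $0$. For $N\ge L$ and $j\geq0$, the Leibniz rule gives
$$
\|\partial_t^jY_{l+1}\|_N\le\tfrac12\|\partial_t^jY_l\|_N+C_{j,N}.
$$
Here $C_{j,N}$ depends only on $B,q,H$ and on bounds for $\|\partial_t^iY_l\|_{N+j}$ with $i<j$. By induction on $j$, all these norms are bounded uniformly in $l$. So the fixed point is smooth in $t$, and all its $t$-derivatives are $O(r^N)$. The equation then gives the same for $r$-derivatives. The iteration preserves independence of $t$. ∎

## 4. An approximate solution to all orders

Let $\Omega=\{0<t\le\frac12,\ 0\le r\le\frac74t\}$. From now on $y=r/t^2$, and $Q,W$ are evaluated at $y$. The *axis* is the set $r=0$.

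**Proposition 5.** *Let $k\ge2$. There are smooth functions $f,g,\omega,\Phi$ of $(t,r^2)$ on $\Omega$, with $\omega,\Phi$ real and $\omega=0$ on the axis, such that*
$$
U=Qf,\qquad V=Qg,\qquad w=W+\omega
$$
*and $\Phi$ make $e_1,e_2,e_3,\mathcal C,\mathcal K$ negligible. Moreover, for all $i,j$ and all $\varepsilon>0$,*
$$
|T^iD^j(f-1,\,g-1)|\lesssim t^{1-\varepsilon}\langle y\rangle,\qquad |T^iD^j(\omega,\Phi)|\lesssim t^{1-\varepsilon}. \tag{4.1}
$$

The proof occupies the rest of this section.

### 4.1. The system in relative variables

Put $G=Q\Gamma$ and $X=(f,g,\Gamma,\omega,\Phi)$. Since $TQ=-2WQ$, we have
$$
Q^{-1}\nabla Q=\mathcal T:=T-2W-i\Phi .
$$
The residuals $e_1/Q,\ e_2,\ e_3,\ e_4/Q,\ e_5/Q$ are
$$
\begin{aligned}
R_1&=Df-\omega f+\rho^2(\mathcal T-1-2imt)g,\\
R_2&=D\omega+Q^2(|f|^2-1+\rho^2|g|^2),\\
R_3&=D\Phi+2Q^2\operatorname{Im}(\bar fg),\\
R_4&=Dg-\omega g-\rho^2\Gamma,\\
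R_5&=(D+2+2W+\omega)\Gamma-(\mathcal T-2)(\mathcal T-1-2imt)g-2Q^2|g|^2g .
\end{aligned}
$$
We always require $\omega=0$ on the axis. Then $R_1,\dots,R_4$ vanish there, and the value of $\mathcal C/Q$ on the axis is
$$
R_0=\big[2kg+(T-2k-i\Phi)f\big]_{r=0}.
$$

### 4.2. Function classes

Use the coordinates
$$
\xi=t\langle y\rangle,\qquad \eta=\langle y\rangle^{-1},
$$
and write $z=1-\eta^2$ and $\ell=\log t$. On $\Omega$ we have $\xi\le2$, and the axis is $\eta=1$. For $t>0$, smoothness in $(\xi,\eta)$ is the same as smoothness in $(t,r^2)$. One computes
$$
t=\xi\eta,\qquad \rho^2=\xi^2z,\qquad D=z(\xi\partial_\xi-\eta\partial_\eta),\qquad T=\xi\partial_\xi-2D,
$$
$$
W=k\,\frac{\eta^{2k}-z^k}{\eta^{2k}+z^k},\qquad Q^2=\frac{4k^2z^k\eta^{2k}}{(\eta^{2k}+z^k)^2}.
$$
In the following definitions, square brackets denote polynomials in the listed quantities:
$$
\begin{aligned}
\mathcal A^{a,b}&=\xi^a\eta^b\,C^\infty([0,2]\times[0,1])[\log\xi,\log\eta],\\
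\mathcal I_d&=\eta^{-d}\,C^\infty([0,1]_\eta)[\log\eta,\ell],\\
\mathcal O_d&=\xi^{d}\,C^\infty([0,2]_\xi)[\log\xi,\ell].
\end{aligned}
$$
The classes $\mathcal A^{a,b}$ are preserved by $D$ and $T$, and their indices add under multiplication. Taylor expansion at $\xi=0$ and at $\eta=0$ gives, respectively,
$$
\mathcal A^{a,b}=t^a\mathcal I_{a-b}+\mathcal A^{a+1,b},\qquad \mathcal A^{a,b}=t^b\mathcal O_{a-b}+\mathcal A^{a,b+1}. \tag{4.2}
$$

We need three integration rules, in which $\ell$ is a parameter.

* **(I1)** If $H\in\mathcal I_d$ vanishes on the axis and $d\ge0$, then $D^{-1}H:=\int_0^yH\,dy'/y'\in\mathcal I_d$.
* **(I2)** If $H\in\mathcal I_d$ vanishes on the axis and $d<0$, then $\int_y^\infty H\,dy'/y'\in\mathcal I_d$.
* **(I3)** If $H\in\mathcal O_d$ and $d>0$, then $\int_0^\xi H\,d\xi'/\xi'\in\mathcal O_d$.

Indeed, $dy/y=-d\eta/(z\eta)$, and in (I1) and (I2) the function $H/z$ is smooth at $\eta=1$. Rules (I2) and (I3) follow by rescaling the interval of integration to $[0,1]$. For (I1), first subtract finitely many Taylor terms at $\eta=0$ and integrate them explicitly.

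Let $\mathcal X^{a,b}$ be the set of tuples $(f,g,\Gamma,\omega,\Phi)$ such that $f,g,\Gamma\in\mathcal A^{a,b}$, the functions $\omega,\Phi\in\mathcal A^{a,b+1}$ are real, and $\omega=0$ on the axis. Put
$$
X_0=(1,\,1,\,1+2W,\,0,\,0).
$$
We say that $X\in X_0+\mathcal X^{1,0}$ has **order $(a,b)$** if
$$
R_1,R_4,R_5\in\mathcal A^{a,b},\qquad R_2,R_3\in\mathcal A^{a,b+1},\qquad R_0\in t^aC^\infty([0,2])[\ell].
$$

The tuple $X_0$ has order $(1,0)$. For it, $R_0=R_3=0$, $R_1,R_4\in\mathcal A^{2,0}$ and $R_2\in\mathcal A^{2,2k}$. The mass term in $R_5$ lies in $\mathcal A^{1,1}$. By (2.5), the rest of $R_5$ equals
$$
\big[(2+2W)(1+2W)-2Q^2\big]-\big[(2+2W)(1+2W)-4Q^2\big]-2Q^2=0 .
$$
This cancellation is the reason the scale $t^2$ is admissible.

### 4.3. Correction near the vortex

**Lemma 6.** *Suppose $X$ has order $(a,b)$, with $b\ge0$ and $1\le a-b\le2k-3$. Then adding a suitable element of $\mathcal X^{a,b}$ gives order $(a+1,b)$.*

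*Proof.* Let $d=a-b$. Use the first expansion in (4.2) to write the leading part of $R_j$ as $-t^aH_j$. Then
$$
H_1,H_4,H_5\in\mathcal I_d,\qquad H_2,H_3\in\mathcal I_{d-1},\qquad H_0\in\mathbb C[\ell].
$$
The functions $H_2,H_3$ are real, and $H_1,\dots,H_4$ vanish on the axis.

We add $t^a(\tilde f,\tilde g,\tilde\Gamma,\tilde\omega,\tilde\Phi)$, with the first three entries in $\mathcal I_d$ and the last two in $\mathcal I_{d-1}$. Put
$$
\nu=a+\partial_\ell,\qquad \mathcal T_0=\nu-2D-2W.
$$
Each of $X-X_0$, $\rho^2$, $t$ and the correction itself carries a factor $\xi$. Hence it suffices to solve the linearized system
$$
\begin{aligned}
D\tilde f-\tilde\omega&=H_1,&\qquad D\tilde\omega+2Q^2\operatorname{Re}\tilde f&=H_2,\\
D\tilde\Phi+2Q^2\operatorname{Im}(\tilde g-\tilde f)&=H_3,& D\tilde g-\tilde\omega&=H_4,
\end{aligned}\tag{4.3}
$$
$$
\big[2k\tilde g+(\nu-2k)\tilde f-i\tilde\Phi\big]_{y=0}=H_0, \tag{4.4}
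$$
$$
(D+2+2W)\tilde\Gamma=H_5+\mathcal M, \tag{4.5}
$$
where
$$
\mathcal M=(\mathcal T_0-2)\big[(\mathcal T_0-1)\tilde g-i\tilde\Phi\big]+(1+2W)(i\tilde\Phi-\tilde\omega)+2Q^2(2\tilde g+\overline{\tilde g}).
$$
The omitted terms lie in $\mathcal A^{a+1,b}$. In $R_2$ and $R_3$ they also contain the factor $Q^2$, so there they lie in $\mathcal A^{a+1,b+1}$.

*Step 1: solving (4.3).* Define
$$
c_2=k^{-2}D^{-1}(Q^2\operatorname{Re}H_1+WH_2),\qquad c_1=D^{-1}\big(c_2+k^{-2}(W\operatorname{Re}H_1-H_2)\big),
$$
$$
\tilde f=c_1W+c_2+iD^{-1}\operatorname{Im}H_1,\qquad \tilde\omega=c_2W-c_1Q^2 .
$$
By (I1), these functions lie in $\mathcal I_d$ and vanish on the axis. By (2.5), they solve the first two equations. Since $\tilde\omega=D^{-1}(H_2-2Q^2\operatorname{Re}\tilde f)$ and $d-1\ge0$, in fact $\tilde\omega\in\mathcal I_{d-1}$. Now put
$$
\tilde g=D^{-1}(H_4+\tilde\omega)\in\mathcal I_d,\qquad \tilde\Phi=D^{-1}\big(H_3-2Q^2\operatorname{Im}(\tilde g-\tilde f)\big)\in\mathcal I_{d-1}.
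$$

*Step 2: the axis condition.* For $\gamma\in\mathbb C[\ell]$, add $\gamma$ to $\tilde g$ and $2(W-k)\operatorname{Im}\gamma$ to $\tilde\Phi$. This preserves (4.3) and changes the left side of (4.4) by $2k\gamma$. So we can arrange (4.4).

*Step 3: modulation.* Let $\mu=y^2Q^2$. This is $z^{k+1}\eta^{2k-2}$ times a smooth positive function of $\eta\in[0,1]$, and $D\mu=(2+2W)\mu$. Let $\operatorname{Av}$ denote the average over $(0,\infty)$ with respect to the finite measure $\mu\,dy/y$. It is defined on $\mathcal I_d$, because $d<2k-2$. We claim that we can also arrange
$$
\operatorname{Av}(H_5+\mathcal M)=0. \tag{4.6}
$$

For any $\alpha,\beta\in\mathbb R[\ell]$, the functions
$$
\tilde f=\alpha W,\qquad \tilde\omega=-\alpha Q^2,\qquad \tilde g=\alpha W-\tfrac12\nu\alpha+i\beta,\qquad \tilde\Phi=2\beta W
$$
solve the homogeneous versions of (4.3) and (4.4). They lie in $\mathcal I_0$, and $\tilde\omega$ vanishes on the axis. Their contribution to $\operatorname{Av}\mathcal M$ has the form
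$$
p_1(\nu)\alpha+ip_2(\nu)\beta
$$
with real polynomials $p_1,p_2$. The highest powers of $\nu$ come from the term $\nu^2\tilde g$ in $\mathcal M$. Thus $p_1$ has leading term $-\nu^3/2$ and $p_2$ has leading term $\nu^2$.

A nonzero real polynomial in $\partial_\ell$ maps $\mathbb R[\ell]$ onto itself. So a suitable choice of $\alpha,\beta$ gives (4.6).

*Step 4: solving (4.5).* By (4.6) we may put
$$
\tilde\Gamma=\frac1\mu\int_0^y\mu\,(H_5+\mathcal M)\frac{dy'}{y'}=-\frac1\mu\int_y^\infty\mu\,(H_5+\mathcal M)\frac{dy'}{y'} .
$$
The first formula shows that $\tilde\Gamma$ is smooth in $y^2$ at the axis. The second formula and (I2) then give $\tilde\Gamma\in\mathcal I_d$. ∎

### 4.4. Correction across the light cone

Let $\vartheta=\xi\partial_\xi$, acting on functions of $(\xi,\ell)$ at fixed $\ell$. On the face $\eta=0$ we have $\xi=r/t$, so the light cone is $\xi=1$. Elements of $\mathcal O_d$ are smooth there.

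**Lemma 7.** *Let $p_0$ be an integer and $p=p_0+\partial_\ell$. Then*
$$
\mathcal L=\vartheta(\vartheta-2k)-\xi^2(\vartheta-p)(\vartheta-p+1)
$$
*maps $\mathcal O_{2k}$ onto $\mathcal O_{2k}$.*

*Proof.* Let $H\in\mathcal O_{2k}$. On polynomials in $\ell$ of bounded degree, $\partial_\ell$ is a nilpotent matrix. So $\mathcal Lh=H$ is a finite system of ODEs, with regular singular points at $\xi=0$ and $\xi=1$.

*Near $\xi=0$.* On $\xi^j$ times a polynomial in $\log\xi$, the operator $\vartheta(\vartheta-2k)$ acts as
$$
(j+\partial_{\log\xi})(j-2k+\partial_{\log\xi}).
$$
This is onto for $j=2k$. For $j>2k$ it is bijective and preserves degree. Hence there is a formal solution starting at $\xi^{2k}$, with bounded degree in the logarithms.

Borel's lemma realizes this series in $\mathcal O_{2k}$, with an error that is flat at $\xi=0$. Lemma 4, applied to the system for $(h,\vartheta h)$, removes the error near $0$. Continuing by the ODE, we get a solution $h_0$ on $(0,1)$ that has the form $\mathcal O_{2k}$ near $0$.

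*Near $\xi=1$.* For $j\ge1$ and $c\in\mathbb C[\ell]$,
$$
\mathcal L\big[(\xi-1)^jc\big]=-2j\big(j-p+k-\tfrac12\big)c\,(\xi-1)^{j-1}+O\big((\xi-1)^j\big).
$$
The coefficient is invertible, since $p_0$ is an integer. So there is a formal power series solution. Apply Borel's lemma, and then Lemma 4 on each side of $\xi=1$, with $r=|\xi-1|$ and $Y=(h,r\partial_rh)$. This gives a smooth solution $h_1$ on $(0,2]$.

*Matching.* For a complex number $p\notin\mathbb Z+\frac12$, the homogeneous equation is hypergeometric in $\xi^2$. It has the solutions
$$
\begin{aligned}
\varphi_0&=\xi^{2k}\,{}_2F_1\big(k-\tfrac p2,\,k+\tfrac{1-p}2;\,k+1;\,\xi^2\big)&&\text{on }[0,1),\\
\varphi_1&={}_2F_1\big(-\tfrac p2,\,\tfrac{1-p}2;\,k-p+\tfrac12;\,1-\xi^2\big)&&\text{on }(0,2].
\end{aligned}
$$
Both are holomorphic in $p$. Let $N(p)$ be their Wronskian matrix at $\xi=\frac12$. At $p=0$ we have $\varphi_1=1$, so $\det N(0)\ne0$. Since $\mathbb C\setminus(\mathbb Z+\frac12)$ is connected, $\det N$ has a nonzero Taylor series at $p_0$.

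Now substitute $p=p_0+\partial_\ell$ by means of Taylor series, which terminate on polynomials in $\ell$. The operator $\det N(p)$ is a power of $\partial_\ell$ times an invertible operator, so it maps $\mathbb C[\ell]$ onto itself. Since $N\operatorname{adj}N=(\det N)\,\mathrm{Id}$, the matrix $N(p)$ maps $\mathbb C[\ell]^2$ onto itself.

We can therefore choose $c_0,c_1\in\mathbb C[\ell]$ so that $h_0+\varphi_0c_0$ and $h_1+\varphi_1c_1$ have the same Cauchy data at $\xi=\frac12$. They agree on $(0,1)$, and together they define the required $h\in\mathcal O_{2k}$. ∎

**Lemma 8.** *Suppose $X$ has order $(a,b)$, with $b\ge0$ and $a-b=2k-2$. Then adding a suitable element of $\mathcal X^{a,b}$ gives order $(a,b+1)$.*

*Proof.* Use the second expansion in (4.2). For $j=1,4,5$, write the leading part of $R_j$ as $-t^bH_j$ with $H_j\in\mathcal O_{2k-2}$. For $j=2,3$, write it as $-t^{b+1}H_j$ with $H_j\in\mathcal O_{2k-3}$ real. We add
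$$
\big(t^b\tilde f,\ t^b\tilde g,\ t^b\tilde\Gamma,\ zt^{b+1}\tilde\omega,\ t^{b+1}\tilde\Phi\big),\qquad \tilde f,\tilde g,\tilde\Gamma\in\mathcal O_{2k-2},\quad\tilde\omega,\tilde\Phi\in\mathcal O_{2k-3}.
$$
This correction lies in $\mathcal X^{a,b}$, so it preserves the condition on $R_0$.

Each of $\omega$, $\Phi$, $t$, $1-z$ and $W+k$ carries a factor $\eta$, and $Q^2$ carries $\eta^{2k}$. Put $p=b+2k-1+\partial_\ell$. To leading order in $\eta$, the operators $D$ and $\mathcal T-1$ act on the coefficient of $t^b$ as $\vartheta$ and $p-\vartheta$. It therefore suffices to solve
$$
\begin{gathered}
\vartheta\tilde f+\xi^2(p-\vartheta)\tilde g=H_1,\qquad \vartheta\tilde\omega=H_2,\qquad \vartheta\tilde\Phi=H_3,\\
\vartheta\tilde g-\xi^2\tilde\Gamma=H_4,\qquad (\vartheta+2-2k)\tilde\Gamma-(\vartheta-p)(\vartheta-p+1)\tilde g=H_5 .
\end{gathered}
$$

By (I3) there is $g_*\in\mathcal O_{2k-2}$ with $\vartheta g_*=H_4$. By Lemma 7 there is $h\in\mathcal O_{2k}$ with
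$$
\mathcal Lh=\xi^2\big[H_5+(\vartheta-p)(\vartheta-p+1)g_*\big].
$$
Then $\tilde g=g_*+h$ and $\tilde\Gamma=\xi^{-2}\vartheta h$ solve the last two equations. The first three are solved by (I3), since $2k-3>0$. ∎

### 4.5. Proof of Proposition 5

*Step 1: iteration.* Starting from $X_0$, repeated use of Lemma 6 gives order $(2k-2,0)$. Lemma 8 followed by Lemma 6 then gives
$$
(b+2k-2,\,b)\ \longrightarrow\ (b+2k-2,\,b+1)\ \longrightarrow\ (b+2k-1,\,b+1)
$$
for $b=0,1,2,\dots$. We obtain corrections $\delta_j\in\mathcal X^{a_j,b_j}$, with $a_j>b_j$ and $b_j\to\infty$. Both indices of the order of $X^{(n)}=X_0+\sum_{j\le n}\delta_j$ tend to infinity.

*Step 2: summation.* Let $\mathcal S^N$ be the space of smooth functions $h$ of $(\xi,\eta)$ on $\Omega$ with
$$
|(\xi\partial_\xi)^i(\eta\partial_\eta)^jh|\le C_{ij}t^N\qquad\text{for all } i,j.
$$
Then $\mathcal A^{a,b}\subset\mathcal S^{\min(a,b)-\varepsilon}$ for every $\varepsilon>0$.

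Fix $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$. Choose $\varepsilon_j\downarrow0$ so that the first $j$ seminorms of $\chi(t/\varepsilon_j)\delta_j$ in $\mathcal S^{b_j-1}$ are at most $2^{-j}$. Put
$$
X=X_0+\sum_j\chi(t/\varepsilon_j)\,\delta_j .
$$
For every $N$ we have $X-X^{(n)}\in\mathcal S^N$ once $n$ is large. Hence $X$ satisfies (4.1), and all its residuals $R_0,\dots,R_5$ lie in $\mathcal S^\infty=\bigcap_N\mathcal S^N$.

*Step 3: the axis.* Let $s=y^2$, so that $D=2s\partial_s$, $\rho^2=t^2s$ and $Q^2=O(s^k)$. We add to $X$ a formal series
$$
\sum_{j\ge0}s^j(f_j,g_j,\Gamma_j,\omega_j,\Phi_j)(t),
$$
chosen so that $R_0$ vanishes and the Taylor series in $s$ of $R_1,\dots,R_5$ vanish.

For $j=0$, take $f_0=\omega_0=\Phi_0=0$. Determine $g_0$ from $R_0$, where its coefficient is $2k$. Then determine $\Gamma_0$ from $R_5$, where its coefficient is $2k+2$.

For $j\ge1$, the $s^j$ coefficients of $R_2,R_1,R_4,R_3,R_5$ determine $\omega_j,f_j,g_j,\Phi_j,\Gamma_j$, in this order. Each new unknown enters algebraically, with coefficient $2j$, or $2j+2k+2$ in the case of $\Gamma_j$.

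By induction, all these functions of $t$ are flat at $t=0$. Borel's lemma with parameter $t$ realizes the series as a correction in $\mathcal S^\infty$ supported in $s\le1$.

After this correction, $R_0=0$, and $R_1,\dots,R_5$ lie in $\mathcal S^\infty$ and vanish to infinite order on the axis. All their $T$- and $D$-derivatives are therefore $O(t^{2N}\min(1,y)^N)=O(r^N)$. Since $t\gtrsim r$ on $\Omega$, the residuals $e_1,\dots,e_5$ are negligible.

*Step 4: recovering the first-order equations.* The functions $c=\mathcal C/Q$ and $\mathcal K$ are smooth in $(t,s)$. They vanish on the axis, because $R_0=0$ and $w=k$ there. By Lemma 3, both
$$
(D-\omega)c-f\mathcal K\qquad\text{and}\qquad D\mathcal K+2Q^2\operatorname{Re}(\bar fc)
$$
vanish to infinite order at $s=0$.

Suppose $c,\mathcal K=O(s^j)$ for some $j\ge1$. The second expression gives $\mathcal K=O(s^{j+1})$, and the first then gives $c=O(s^{j+1})$. So $Y=(\mathcal C,\mathcal K)$ and its $t$-derivatives vanish to infinite order on the axis, for each $t>0$.

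It remains to make this uniform in $t$. By Lemma 3, $DY=BY+H$ with $H$ negligible and $B$ real-linear in $(w,U)$. By (4.1) and the bound $Q\lesssim\langle y\rangle^{-k}$, all $T^iD^jB$ are bounded. With $L=\sup|B|$, Gronwall's inequality gives
$$
|Y(t,r)|\le\int_0^r(r/r')^L\,|H(t,r')|\,\frac{dr'}{r'}=O(r^N)
$$
uniformly on $\Omega$. By induction, each $T^iY$ solves the same system with a negligible source, so it obeys the same bound. The $D$-derivatives are controlled by the equation. Thus $\mathcal C$ and $\mathcal K$ are negligible. ∎

## 5. Proof of Theorem 1

### 5.1. An exact solution on a neighbourhood of the cone

Put $\hat V=\rho V$ and $\hat\Phi=\rho\Phi$. The equations $e_1=\rho\,\mathcal C=e_2=\rho e_3=0$ read
$$
\begin{aligned}
r\partial_rU+r\partial_t\hat V&=wU+i\hat\Phi\hat V+2imr\hat V,&\qquad r\partial_rw&=-|U|^2-|\hat V|^2,\\
r\partial_r\hat V+r\partial_tU&=(1-w)\hat V+i\hat\Phi U,& r\partial_r\hat\Phi&=\hat\Phi-2\operatorname{Im}(\bar U\hat V).
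\end{aligned}
$$
For $Z=(U+\hat V,\,U-\hat V,\,w,\,\hat\Phi)\in\mathbb C^2\times\mathbb R^2$, this system has the form
$$
r(\partial_r+\Lambda\partial_t)Z=B_0(r)Z+q(Z),\qquad\Lambda=\operatorname{diag}(1,-1,0,0), \tag{5.1}
$$
where $B_0$ is affine in $r$ and $q$ is quadratic.

Proposition 5 gives an approximate solution $Z_*$ on $\Omega$. Its error $\mathcal E$, the left side of (5.1) minus the right side, is negligible. By (4.1), all $T^iD^jZ_*$ are bounded.

Let $\zeta$ be a product of smooth cutoffs in $\rho$ and in $t$. Take it equal to $1$ on $\{\rho\le\frac32,\ t\le\frac14\}$ and supported in $\{\rho<\frac74,\ t<\frac12\}$. Extend
$$
B=\zeta\,\big(B_0+q'(Z_*)\big),\qquad H=-\zeta\mathcal E
$$
by zero to $\mathbb R\times(0,1]$. Since $t\gtrsim r$ on the support of $\zeta$, these satisfy the hypotheses of Lemma 4. Let $Y$ be the resulting negligible solution. Then $Z=Z_*+Y$ solves (5.1) exactly on
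$$
\Omega'=\{0<t\le\tau_0,\ r\le\tfrac32t\},\qquad \tau_0=\min(\tfrac14,\tfrac23r_0).
$$
For this solution, (2.4) gives $D\mathcal K=0$. Since $\mathcal K\to0$ as $r\to0$, we get $\mathcal K=0$. So all of (2.2) holds.

Up to negligible terms, each of $u/r^{k-1}$, $v/r^k$, $(w-k)/r^2$ and $\phi$ is a smooth function of $(t,r^2)$. Hence (2.1) defines a smooth solution of (CSD) on $\Omega'$, including the axis.

Since $Q/r\lesssim t^{-2}\langle y\rangle^{-k-1}$ and $\langle y\rangle\lesssim t^{-1}$ on $\Omega'$, estimate (4.1) gives
$$
|u-Q/r|+|v|\lesssim t^{-1-\varepsilon}\langle y\rangle^{-k},\qquad |w-W|\lesssim t^{1-\varepsilon}. \tag{5.2}
$$
As $Q/r=t^{-2}\Psi_k(x/t^2)$, this solution satisfies (1.1).

### 5.2. The Cauchy problem

Any smooth solution can be put in the gauge $A_0=0$ without changing its data. In that gauge, the Dirac equation and the equations for $F_{0j}=\partial_0A_j$ form a semilinear symmetric hyperbolic system for $(\psi,A-\mathring A)$. The constraint on $F_{12}$ propagates because $\partial_\mu J^\mu=0$.

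We use the standard facts for such systems. Smooth data have a unique maximal smooth solution. The speed of propagation is at most $1$. The solution continues as long as $(\psi,A)$ stays bounded. Here a bound on $\psi$ suffices, because $|\partial_0A_j|\le|\psi|^2$.

Fix $\tau<\tau_0$ and take the solution of §5.1 at $t=\tau$, that is, at $x^0=0$. Multiply its spinor by a radial cutoff with values in $[0,1]$, equal to $1$ for $r\le\frac54\tau$ and supported in $r<\frac32\tau$. Call the result $\mathring\psi$, and put
$$
\mathring A=-\Big(\int_0^r|\mathring\psi|^2\,r'dr'\Big)\,d\theta .
$$
These are smooth data. They agree with the data of §5.1 for $r\le\frac54\tau$. By the equation for $w_r$,
$$
2\pi\big(k-w(\tau,\tau)\big)\le\|\mathring\psi\|_{L^2}^2\le2\pi\big(k-w(\tau,\tfrac32\tau)\big).
$$
By (5.2), both bounds tend to $4\pi k=2\pi\kappa k$ as $\tau\to0$.

By finite speed of propagation, the solution with these data is gauge equivalent in the cone $r\le t$ to the solution of §5.1, for as long as it exists. By (1.1), its lifespan is at most $\tau$.

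### 5.3. No earlier singularity

Suppose the solution exists only for $t\in(t_*,\tau]$, with $t_*>0$. It is bounded in the cone $r\le t$ on this interval. We bound it in the region $r\ge t$.

By uniqueness, the solution keeps the rotational symmetry of its data. A radial gauge transformation that removes $A_r$ puts it in the form (2.1). By (2.2), the functions $\pi_\pm=\sqrt r\,(u\pm v)$ satisfy
$$
\big(\partial_t\pm\partial_r-i(\phi+m)\big)\pi_\pm=\Big(\pm\frac{w-\frac12}{r}-im\Big)\pi_\mp .
$$
Charge conservation gives $|w-k|\le\|\mathring\psi\|_{L^2}^2/2\pi$. So the coefficient on the right is bounded for $r\ge t_*$. The real potential $\phi+m$ does not affect $|\pi_\pm|$.

Let $M(t)=\sup_{r\ge t}(|\pi_+|+|\pi_-|)$. Follow each characteristic in the direction of increasing $t$, until it meets $t=\tau$ or the cone $r=t$. The solution is bounded on both sets, so
$$
M(t)\le C+C\int_t^\tau M(t')\,dt'\qquad(t_*<t\le\tau).
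$$
By Gronwall's inequality, $\psi$ is bounded. The solution then continues past $t_*$, a contradiction. The lifespan is exactly $\tau$, and Theorem 1 is proved. ∎

## 6. Proof of Corollary 2

**(a)** Choose $\tau$ so small that the discs $B_j$ of radius $3\tau$ about the given points are disjoint. Let $(A^{(j)},\psi^{(j)})$ be the translate to the $j$-th point of the solution of Theorem 1, in the gauge $A_0=0$.

For $x^0<\tau$, the spinor $\psi^{(j)}$ is supported in $B_j$. On $B_j$, the form $\sum_{i\ne j}A^{(i)}$ is closed and independent of time, so it equals $d\chi_j$ for a smooth function $\chi_j(x)$. Then
$$
A=\sum_jA^{(j)},\qquad \psi=\sum_je^{i\chi_j}\psi^{(j)}
$$
is the required solution.

**(b)** Let $\mathfrak g$ be the Lie algebra, with an invariant inner product, and let $\mathfrak t$ be a maximal abelian subalgebra. Let $e$ be a unit weight vector with nonzero weight. Define $h\in\mathfrak g$ by
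$$
\langle h,X\rangle=-i\langle X\cdot e,e\rangle\qquad(X\in\mathfrak g).
$$
The right side vanishes on $[\mathfrak t,\mathfrak g]$. So $h$ commutes with $\mathfrak t$, and hence $h\in\mathfrak t$. Also $h\ne0$ and $h\cdot e=i|h|^2e$.

Take the spinor $\psi\otimes e$ and the connection $-|h|^{-2}A\,h$. The covariant derivative is $(\mathbf D_\mu\psi)\otimes e$, the curvature is $-|h|^{-2}F\,h$, and the $\mathfrak g$-valued current is $J^\mu h$. The non-abelian system thus reduces to (CSD) with a real mass and a nonzero coupling constant, and Theorem 1 applies. ∎

## References

[A] *Almost optimal local well-posedness of the Chern–Simons–Dirac system in the Coulomb gauge*, preprint, arXiv:1912.11353.

[BBS] L. Bergé, A. de Bouard, J.-C. Saut, *Blowing up time-dependent solutions of the planar, Chern–Simons gauged nonlinear Schrödinger equation*, Nonlinearity 8 (1995).

[BCM1] N. Bournaveas, T. Candy, S. Machihara, *Local and global well-posedness for the Chern–Simons–Dirac system in one dimension*, arXiv:1110.6345.

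[BCM2] N. Bournaveas, T. Candy, S. Machihara, *A note on the Chern–Simons–Dirac equations in the Coulomb gauge*, Discrete Contin. Dyn. Syst. 34 (2014).

[BW] J. Bourgain, W. Wang, *Construction of blowup solutions for the nonlinear Schrödinger equation with critical nonlinearity*, Ann. Scuola Norm. Sup. Pisa 25 (1997).

[CC] D. Chae, K. Choe, *Global existence in the Cauchy problem of the relativistic Chern–Simons–Higgs theory*, Nonlinearity 15 (2002).

[CKP] Y. M. Cho, J. W. Kim, D. H. Park, *Fermionic vortex solutions in Chern–Simons electrodynamics*, Phys. Rev. D 45 (1992).

[CO] M. Chae, S.-J. Oh, *Small data global existence and decay for relativistic Chern–Simons equations*, arXiv:1512.03039.

[DS] P. D'Ancona, S. Selberg, *Global well-posedness of the Maxwell–Dirac system in two space dimensions*, arXiv:1004.1715.

[GP] A. Grünrock, H. Pecher, *Global solutions for the Dirac–Klein–Gordon system in two space dimensions*, Comm. PDE 35 (2010).

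[H] H. Huh, *Cauchy problem for the fermion field equation coupled with the Chern–Simons gauge*, Lett. Math. Phys. 79 (2007).

[HO] H. Huh, S.-J. Oh, *Low regularity solutions to the Chern–Simons–Dirac and the Chern–Simons–Higgs equations in the Lorenz gauge*, Comm. PDE 41 (2016).

[JP] R. Jackiw, S.-Y. Pi, *Soliton solutions to the gauged nonlinear Schrödinger equation on the plane*, Phys. Rev. Lett. 64 (1990).

[K] I. Kadar, *Smooth finite time singularity formation without quantization*, arXiv:2603.14985.

[KKO] K. Kim, S. Kwon, S.-J. Oh, *Blow-up dynamics for smooth finite energy radial data solutions to the self-dual Chern–Simons–Schrödinger equation*, arXiv:2010.03252.

[KST] J. Krieger, W. Schlag, D. Tataru, *Renormalization and blow up for charge one equivariant critical wave maps*, Invent. Math. 171 (2008).

[LB] S. Li, R. K. Bhaduri, *Planar solitons of the gauged Dirac equation*, Phys. Rev. D 43 (1991).

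[LY] K. Lee, C. Yang, *Long-range scattering for 2D Dirac–Hartree equations*, arXiv:2608.12672.

[O] M. Okamoto, *Well-posedness of the Cauchy problem for the Chern–Simons–Dirac system in two dimensions*, J. Hyperbolic Differ. Equ. 10 (2013).

[P] H. Pecher, *Low regularity solutions for Chern–Simons–Dirac systems in the temporal and Coulomb gauge*, arXiv:1510.08750.

[ST] S. Selberg, A. Tesfahun, *Global well-posedness of the Chern–Simons–Higgs equations with finite energy*, Discrete Contin. Dyn. Syst. 33 (2013).
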